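\documentclass[oneside,leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=22cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\1{\mathbf{1}}
\def\TT{\mathcal{T}}
\def\FF{\mathcal{F}}
\def\EE{\mathcal{E}}
\def\eps{\varepsilon}
\def\uM{\underline{M}}
\DeclareMathOperator{\osc}{osc}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\step}[1]{\medskip\noindent{\sc #1}}

\begin{document}

\title[Branching random walks with selection]{Cumulants and large deviations for branching random walks with selection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
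We study the branching random walk in which only the $N$ rightmost particles of each generation are kept. For bounded steps with a bounded density we prove the conjecture of Brunet, Derrida, Mueller and Munier on the diffusion constant and all higher cumulants of the position of the population. We also describe its large deviations, which have three regimes as $N\to\infty$, and deduce limit theorems for first passage times.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Branching random walk with selection}
Fix integers $b,N\ge2$ and a real random variable $X$. A population of $N$ particles lives on the line. In one step every particle is replaced by $b$ children, displaced from their parent by independent copies of $X$, and then all but the $N$ rightmost children are removed. This process is called the $N$-branching random walk. We denote by $M_n$ the position of its rightmost particle after $n$ steps and put
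$$\Psi(s)=\log\big(b\,\E e^{sX}\big).$$

If no particles are removed, then $M_n/n\to\rho^*=\inf_{s>0}\Psi(s)/s$ (Hammersley \cite{hammersley}, Kingman \cite{kingman}, Biggins \cite{biggins}) and the fluctuations of $M_n$ are of order one (A\"id\'ekon \cite{A}). For $\rho^*<0$, Buraczewski and Ma\'slanka \cite{BM} proved a law of large numbers, a central limit theorem and large deviation estimates for the first passage time of $M_n$ over a high level. Their paper is the starting point of this one. We ask what becomes of the fluctuations and the large deviations when the population is finite.

Brunet and Derrida \cite{BD1} discovered that a finite population is slowed down by an amount of order $\log^{-2}N$. This was proved by B\'erard, Gou\'er\'e \cite{BG}, and for the noisy F-KPP equation by Mueller, Mytnik, Quastel \cite{MMQ}. Simulations \cite{BD2} showed that such a population also diffuses, with a diffusion constant of order $\log^{-3}N$. Brunet, Derrida, Mueller and Munier \cite{BDMM} then predicted the full statistics: for every $k\ge2$ the $k$th cumulant of the position grows linearly in time, at a rate proportional to $k!\,\zeta(k)/\log^3N$.

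The closest rigorous results concern branching Brownian motion. Berestycki, Berestycki and Schweinsberg \cite{BBS} confirmed the mechanism behind the prediction in a model where selection is replaced by an absorbing line. Maillard \cite{M} proved that the $N$-particle branching Brownian motion, started from a particular initial law, converges on the time scale $\log^3N$ to the predicted L\'evy process. As he points out, this says nothing about longer times. In the conjecture, and in the definition of the diffusion constant, time tends to infinity first and $N$ afterwards.

In this paper we prove the conjecture for the $N$-branching random walk with bounded steps (Theorem \ref{thm:cum}). We then find the behaviour for large $N$ of
\begin{equation}\label{eq:Lambda}
\Lambda_N(s)=\lim_{n\to\infty}\frac1n\log\E e^{sM_n}
\end{equation}
for every real $s$ (Theorem \ref{thm:ld}), and we apply both results to first passage times.

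\subsection{Main results}
We assume throughout that \emph{$X$ has a bounded density with compact support}. This covers the classical example of uniform steps. The infimum defining $\rho^*$ is then attained at a unique point $\alpha$. Replacing $X$ by $\alpha(X-\rho^*)$, we may and do assume that
$$\Psi(1)=\Psi'(1)=0,\qquad\text{and we put }\sigma^2=\Psi''(1).$$
The initial configuration is deterministic and arbitrary. The limit \eqref{eq:Lambda} and the speed $v_N=\lim \E M_n/n$ exist and do not depend on it, see \eqref{eq:sandwich}. We write $\kappa_k(\cdot)$ for the $k$th cumulant.

\begin{thm}[Cumulants and central limit theorem]\label{thm:cum}
For all large $N$ and all $k\ge2$ the limit $\kappa_{k,N}=\lim_{n\to\infty}\kappa_k(M_n)/n$ exists and does not depend on the initial configuration. There is $c>0$ such that for each $k\ge2$
\begin{equation}\label{eq:cum}
\kappa_{k,N}=\frac{\pi^2\sigma^2\,k!\,\zeta(k)}{\log^3N}\big(1+O(\log^{-c}N)\big),\qquad N\to\infty.
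\end{equation}
Moreover, for every large $N$, $(M_n-nv_N)/\sqrt n$ converges in law to a centred Gaussian variable with variance $\kappa_{2,N}\sim\pi^4\sigma^2/(3\log^3N)$.
\end{thm}

Without the normalization, the factor $\sigma^2$ in \eqref{eq:cum} becomes $\alpha^{2-k}\Psi''(\alpha)$.

The function $z\mapsto\sqrt z\coth\sqrt z=1+2\sum_{j\ge1}z/(z+\pi^2j^2)$ is an increasing bijection from $(-\pi^2,\infty)$ onto $\R$. Let $\Theta$ be its inverse.

\begin{thm}[Large deviations]\label{thm:ld}
The following hold as $N\to\infty$. If $s<1$, then
\begin{equation}\label{eq:ld1}
\big(\Lambda_N(s)-sv_N\big)\log^3N\longrightarrow\pi^2\sigma^2\sum_{j\ge1}\frac{s^2}{j(j-s)}.
\end{equation}
If $\theta\in\R$, then
\begin{equation}\label{eq:ld2}
\Lambda_N\Big(1+\frac\theta{\log N}\Big)\log^2N\longrightarrow\frac{\sigma^2}2\,\Theta(\theta).
\end{equation}
If $s>1$ and $\bar s\in(0,1)$ is defined by $\Psi(\bar s)/\bar s=\Psi(s)/s$, then
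\begin{equation}\label{eq:ld3}
\Psi(s)-\Lambda_N(s)=N^{1-s/\bar s+o(1)}.
\end{equation}
\end{thm}

For instance $\Lambda_N(1)\sim-\pi^2\sigma^2/(8\log^2N)$, which is one quarter of the Brunet--Derrida correction. To discuss first passage times we restore the drift: for a given $\rho^*\in\R$ let
$$\tau_u=\inf\{n:\;M_n+\rho^*n>u\}.$$

\begin{cor}[First passage times]\label{cor:fp}
Let $N$ be large. If $\mu=\rho^*+v_N>0$, then $(\tau_u-u/\mu)/\sqrt u$ converges in law, as $u\to\infty$, to a centred Gaussian variable with variance $\kappa_{2,N}/\mu^3$.

If $\rho^*<0$ and the equation $\Psi(s)+\rho^*s=0$ has two roots $\alpha_1<1<\alpha_0$, then
$$\lim_{u\to\infty}\frac1u\log\P[\tau_u<\infty]=-\alpha_0-N^{1-\alpha_0/\alpha_1+o(1)}.$$
\end{cor}

The second case is the one studied in \cite{BM}. Without selection the limit equals $-\alpha_0$ (Jelenkovi\'c, Olvera-Cravioto \cite{JO}). Formula \eqref{eq:ld1} is the prediction of \cite{BDMM} written as a generating function. In the regime \eqref{eq:ld3}, Derrida, Shi \cite{DS} and A\"id\'ekon, Hu, Shi \cite{AHS} bounded the effect of selection on branching Brownian motion from above by a negative power of $N$. We know of no earlier matching lower bound, and of no earlier description of the window \eqref{eq:ld2}.

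Theorem \ref{thm:cum} rests on two estimates. The first is a L\'evy approximation on the time scale $\log^3N$ whose error is a negative power of $\log N$. The second shows that the initial configuration is forgotten in time $\log^3N(\log\log N)^{C}$. Together they allow us to exchange the limits in $n$ and $N$.

Several ideas are borrowed. The strip of width $\log N+3\log\log N$ and its sine weight come from \cite{BDMM,BBS,M}, the monotone coupling from \cite{BG}, multiplicative martingales from Neveu \cite{N}, and the spine from Lyons \cite{Ly}; a spine was applied to selection in \cite{DS}. Profiles at the left edge of the population were found by Wiener--Hopf methods in Durrett, Remenik \cite{DR}. Matching such a profile with a linear tail at an intermediate distance follows Nolen, Roquejoffre, Ryzhik \cite{NRR}.

\section{Auxiliary definitions and results}

\subsection{Some further definitions}
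Put
$$L=\log N+3\log\log N,\qquad K=\sqrt{\log L},\qquad m_0=L^2/\log^7L,$$
and fix $B\ge2$ with $|X|\le B-1$. Note that $Ne^{-L}=\log^{-3}N$. We take $N$ large and omit integer parts. The constants $c,C>0$ depend neither on $N$ nor on the initial configuration. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability at most $\exp(-c\log^5L)$. We freely intersect $L^C$ such events.

A configuration is a vector $x_1\ge\dots\ge x_N$, identified with its counting measure $\eta$. Its \emph{shape} is its class modulo translations. We write
$$\eta[f,a]=\sum_if(x_i-a),\qquad\eta[f]=\eta[f,0],\qquad Y(\eta)=\log\sum_ie^{x_i}.$$
Let $\eta_n$ be the configuration at time $n$, $\FF_n$ the history up to that time, $\uM_n$ the leftmost position, $Y_n=Y(\eta_n)$ and $U_n(x)=\eta_n((x,\infty))$. The children removed at step $n$ form a measure $\partial_n$, whose rightmost atom is denoted by $\ell_n$. Clearly
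\begin{equation}\label{eq:grow}
U_{n+1}(x-B)\ge\min(N,bU_n(x)),
\end{equation}
so that $M_n-\uM_n\le CL$ for $n\ge CL$.

All systems can be driven by one i.i.d.\ array, by giving the $j$th child of the particle of rank $i$ at step $n$ the displacement $X_{n,i,j}$. This \emph{rank coupling} commutes with translations and preserves the coordinatewise order, also if the lower system has fewer particles or a smaller $N$. In particular it does not increase the sup distance. For the system started from $N\delta_0$ it gives, with $M'$ an independent copy,
\begin{equation}\label{eq:sandwich}
M_n+M'_k-CL\le M_{n+k}\le M_n+M_k',\qquad\text{hence}\quad\big|\log\E e^{sM_n}-n\Lambda_N(s)\big|\le C|s|L.
\end{equation}
We use three operators:
$$Pf(x)=b\,\E f(x+X),\qquad P^*f(x)=b\,\E f(x-X),\qquad\TT f(x)=-b\log\E e^{-f(x+X)}.$$
If $\eta'$ consists of all the children of $\eta$, then $\E\eta'[f]=\eta[Pf]$ and $\E e^{-\eta'[f]}=e^{-\eta[\TT f]}$.

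\subsection{Estimates for the associated random walk}
Let $S_n$ be the random walk whose step $\xi$ is given by $\E f(\xi)=b\,\E[e^Xf(X)]$. It is centred with variance $\sigma^2$. Let $p_n$ be the density of $S_n$ and $\mathfrak g_n$ the centred Gaussian density of variance $\sigma^2n$. By the local limit theorem \cite[Chapter VII]{Petrov},
\begin{equation}\label{eq:llt}
\sup|p_n-\mathfrak g_n|\le C/n.
\end{equation}
For $y\ge0$ put $q_n(y)=\E[e^{-S_n};\;y+S_k>0\text{ for }1\le k\le n]$. This is the mean number of descendants in generation $n$ of a particle at $y$, if particles are killed on $(-\infty,0]$ and there is no selection. The ballot estimates \cite[Appendix A]{Shi} and Hoeffding's inequality give, for $n\ge1$,
\begin{equation}\label{eq:ballot}
cn^{-3/2}\le q_n(0)\le1,\qquad q_n(y)\le Ce^y\min\big((1+y)n^{-3/2},\;e^{-y/2}+e^{-cy^2/n}\big).
\end{equation}

\begin{lem}\label{lem:harm}
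Suppose that $|f(y)|\le C(1+y)$ for $y\ge0$ and $|\E f(y-\xi)-f(y)|\le Ce^{-cy}$ for $y\ge B$. Then $f(y)=ay+a'+O(e^{-c'y})$ as $y\to\infty$, for some $a,a'$ and $c'>0$.
\end{lem}
\begin{proof}
Put $f_0(y)=(f(y)-ay-a')\1_{y\ge0}$ and $g=f_0-p_1*f_0$. Then $g$ vanishes near $-\infty$ and decays exponentially. The Laplace transforms satisfy $\hat g=(1-\hat p_1)\hat f_0$ for $\Re z>0$. In a thin strip around the imaginary axis, $1-\hat p_1$ has a double zero at $0$, has no other zeros, and tends to $1$ at infinity. Choose $a,a'$ so that $\hat g(0)=\hat g'(0)=0$. The continuous function $p_2*f_0=f_0-g-p_1*g$ has the transform $\hat p_1^2\hat g/(1-\hat p_1)$. This is analytic in the strip, and integrable on vertical lines because $p_1\in L^2$. Move the line of inversion to the left.
\end{proof}

\subsection{Two travelling waves}
The first wave describes the right edge of the population. There is a random variable $D\ge0$ with the same law as $\sum_{i\le b}e^{X_i}D_i$, where the $X_i,D_i$ are independent copies of $X,D$, and with $1-\E e^{-tD}\sim t\log(1/t)$ as $t\to0$. See \cite[Theorem 2.18]{DL} or \cite[Theorem 2.1]{BIM}. Thus $\varphi(x)=-\log\E\exp(-e^xD)$ satisfies $\TT\varphi=\varphi$. It is a concave function of $e^x$ vanishing at $e^x=0$, and $\varphi(x+B)\ge b\varphi(x)$. Hence
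\begin{equation}\label{eq:phi'}
c\varphi\le\varphi'\le\varphi.
\end{equation}
Differentiating $\TT\varphi=\varphi$ gives $\varphi'=P\varphi'+O(x^2e^{2x})$ as $x\to-\infty$, so Lemma \ref{lem:harm} applies to $e^y\varphi'(-y)$. After replacing $\varphi$ by a translate we obtain $A>0$ and $\chi\in(1,3/2)$ such that
\begin{equation}\label{eq:r}
\varphi(x)=-Axe^x+r(x),\qquad|r(x)|+|r'(x)|\le Ce^{\chi x}\quad(x\le1).
\end{equation}

The second wave describes the left edge. Let $R$ be the renewal function of the ascending ladder heights of $S$, with $R=0$ on $(-\infty,0)$. For $u\ge0$ we have $R(u)\asymp1+u$ and $\E R(u-\xi)=R(u)$, see \cite[Appendix A]{Shi}. Let $\nu$ be the probability density proportional to $e^{-u}R(u)$, and put $V(x)=\int_x^\infty\nu$ and $V_\ell=V(\cdot-\ell)$. Then $P^*\nu=\nu+\nu_0$, where $\nu_0\ge0$ lives on $[-B,0)$. The function $P^*\nu$ is continuous and is positive at $0$. Lemma \ref{lem:harm} gives $e^u\nu(u)=A_1u+A_2+o(1)$ with $A_1>0$. Consequently
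\begin{equation}\label{eq:V}
V(u)=(A_1u+O(1))e^{-u}\quad(u\ge0),\qquad\int e^u\nu_0(u)\,du=\lim_{y\to\infty}\E\int_y^{y-\xi}e^u\nu(u)\,du=\frac{A_1\sigma^2}2.
\end{equation}

\subsection{Test functions}
Let $w$ be large and $\omega=\pi/w$. Apply the implicit function theorem to $\omega^{-1}\operatorname{Im}(\Psi(z)/z)$ at $z=\beta+i\omega$. It gives real numbers
$$\beta=1+O(w^{-2}),\qquad\eps_w=\frac{\pi^2\sigma^2}{2w^2}+O(w^{-4})$$
such that $\Psi(z)+\eps_wz=0$. Hence $g_w(x)=-A\omega^{-1}e^{\beta x}\sin(\omega x)$ solves $Pg_w(x+\eps_w)=g_w(x)$. Define
$$g_w^+=g_w\1_{[-w,0]},\qquad\phi_w=(g_w+r)\1_{(-\infty,0]}+\varphi\1_{(0,\infty)},\qquad h_w(x)=\varphi(x)\vartheta(x/w),$$
where $\vartheta(t)$ equals $0$ for $t\le-1$, $\sin(\pi t)/(\pi t)$ for $-1<t<0$, and $1$ for $t\ge0$. From \eqref{eq:phi'} and \eqref{eq:r} we read off
\begin{equation}\label{eq:h}
\begin{gathered}
h_w(x)\asymp e^x\min(1-x,x+w)\ \text{ on }[-w,0],\qquad h_w(x+y)\ge e^{cy}h_w(x)\ \text{ for }y\ge0,\\
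ch_w-Ce^{-w}\le\phi_w\le C(h_w+e^{-w}),\qquad|\phi_w(x)-\varphi(x)|\le Cw^{-2}e^{0.9x}\1_{x\le0}.
\end{gathered}
\end{equation}

\begin{lem}\label{lem:test}
For large $w$ and all $x$,
\begin{equation}\label{eq:approx}
|\TT\phi_w(x+\eps_w)-\phi_w(x)|\le Cw^{-2}e^{\chi x}.
\end{equation}
There are also $\delta_0\in(0,1)$ and functions $f_w$ such that
$$\TT f_w(x+\eps_w)\ge f_w(x),\qquad ch_w\le f_w\le C(h_w+e^{-w}),$$
with $f_w=0$ on $(-\infty,-w-\delta_0)$ and $f_w\ge ce^{-w}$ elsewhere. In particular $f_w(x)\le Cwe^x$.
\end{lem}
\begin{proof}
Put $\mathcal N=P-\TT$. If $|f_1|,|f_2|\le\mu\le C$ on $[x-B,x+B]$, then $|\mathcal Nf_1-\mathcal Nf_2|(x+\eps_w)$ is at most $C\mu$ times the supremum of $|f_1-f_2|$ on this interval. Since $Pr-r=\mathcal N\varphi$, for $x\le-B$ the difference in \eqref{eq:approx} equals
$$r(x+\eps_w)-r(x)+(\mathcal N\varphi-\mathcal N\phi_w)(x+\eps_w)=O(w^{-2}e^{\chi x}).$$
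For $x>-B$ use \eqref{eq:phi'} and the fact that $\TT$ is $b$-Lipschitz in the sup norm.

Let $\psi=\frac12(\phi_w+w^{-1}e^{\chi x}\1_{x\le0})$. We claim that $\TT\psi(x+\eps_w)\ge\psi(x)$. By Jensen's inequality $\TT\psi\ge\frac12\TT(2\psi)$. This settles the case $x\ge B$, as $\varphi$ increases. It also settles the case $x\le-x_0$, for a large constant $x_0$, because there
$$\TT(2\psi)(x+\eps_w)-2\psi(x)\ge w^{-1}e^{\chi x}\big(e^{\Psi(\chi)}-1-Cw^{-1}-Ce^{0.9x}\big)\ge0.$$
On $[-x_0,B]$ the continuous function $\TT(\varphi/2)-\varphi/2$ is strictly positive, and $\psi=\varphi/2+O(1/w)$. This proves the claim.

Choose $\delta_0$ with $\P[X>2\delta_0]>0$, and let $f_w=\max(\psi,c_0e^{-w})\1_{[-w-\delta_0,\infty)}$. We have $\psi\le0$ on $[-w-2B,-w-\delta_0]$ and $\psi\ge ce^{-w}$ on $[-w+\delta_0,\infty)$. For $x\ge-w-\delta_0$ the first fact gives $\TT f_w(x+\eps_w)\ge\psi(x)$. The second gives $\TT f_w(x+\eps_w)\ge c_0e^{-w}$ if $c_0$ is small.
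\end{proof}

We measure the position of a configuration by the unique number $H=H(\eta)$ such that $\eta[h_L,H]=1$, and we put $H_n=H(\eta_n)$. The map $H$ is monotone and commutes with translations, so it is $1$-Lipschitz in the sup distance. By \eqref{eq:h},
\begin{equation}\label{eq:H}
H-C\log L\le Y\le H+C,\qquad|H_n-M_n|\le CL,\qquad|H_{n+1}-H_n|\le C.
\end{equation}

\subsection{Comparison at the left edge}
Give each initial particle the colour $1$ or $2$, and let children inherit colours. A superscript $i$ refers to the particles of colour $i$. Write the number of children of $\eta^i_n$ in $(x,\infty)$ as $P^*U^i_n(x)+\EE_n^i(x)$. Then
\begin{equation}\label{eq:rec}
U^i_{n+1}(x)=(P^*U^i_n+\EE^i_n)(x\vee\ell_{n+1}),\qquad U_{n+1}=\min\big(N,P^*U_n+\EE_n^1+\EE_n^2\big).
\end{equation}
The function $\EE_n=|\EE_n^1|+|\EE_n^2|$ satisfies $\EE_n(x)\le bU_n(x-B)\le Ce^{Y_n-x}$. Let $\mathcal A$ be the event that
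$$\sup\EE_n\le N^{0.6}\quad\text{and}\quad Y_n\le Y_k+\log^5L\qquad\text{for all }k\le n\le L^4.$$
It holds w.o.p. For the first condition, use Hoeffding's inequality at points where $P^*U_n^i$ takes integer values, and monotonicity in between. For the second, note that $e^{Y_n}$ is a supermartingale.

Let $Q_\ell d(x)=P^*d(x\vee\ell)$. This is a positive linear operator and $Q_\ell V_\ell=V_\ell$.

\begin{lem}\label{lem:edge}
Let $\ell\ge Y_0-L-\log^2L$ and $n\le m_0$. Suppose that nonnegative functions $d_k$ satisfy
\begin{equation}\label{eq:sub}
d_{k+1}(x)\le Q_\ell d_k(x)+\EE_k(x\vee\ell),\qquad k<n.
\end{equation}
Then on $\mathcal A$ we have $d_n\le Q_\ell^nd_0+NL^{-4}$. If moreover $n\ge L$ and $d_0\le U_0+CNV_\ell$, then
\begin{equation}\label{eq:kernel}
Q_\ell^nd_0\le Cn^{-3/2}\sum_{0\le j\le\sqrt n\log^3L}(1+j)e^jd_0\{j\}+NL^{-4}.
\end{equation}
Here $d\{j\}$ is the supremum of $d$ on $[\ell+j,\ell+j+1)$ for $j\ge1$, and on $(-\infty,\ell+1)$ for $j=0$.
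\end{lem}
\begin{proof}
On tail functions of measures, $Q_\ell$ acts as one step of branching followed by killing below $\ell$. Since $d\le\sum_jd\{j\}\1_{(-\infty,\ell+j+1)}$, we get $Q_\ell^kd\le\sum_jd\{j\}q_k(j+1)$. Now \eqref{eq:kernel} follows from \eqref{eq:ballot} and $U_0(x)\le e^{Y_0-x}$. Apply the same bound to each noise term. The indices $j\le L/4$ contribute at most $CN^{0.6}e^{L/4}$. The others contribute at most $N\exp(2\log^5L-c\log^7L)$.
\end{proof}

This lemma is deterministic, so $\ell$ may be random and the starting time may be any $k\le L^4-m_0$. By \eqref{eq:rec} and the monotonicity of $U_k$, the functions $(U_k-NV_\ell)^+$ satisfy \eqref{eq:sub}. So do the functions $(Q_\ell^kd-U_k)^+$, provided $Q_\ell^kd\le N$ for all $k$. In particular one can take $d=NV_\ell$.

\begin{lem}\label{lem:barrier}
With overwhelming probability,
\begin{equation}\label{eq:apriori}
\ell_{m_0}\le H_0-L+2K/3,
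\end{equation}
\begin{equation}\label{eq:mono}
\uM_n\ge\uM_0-C\log L\quad\text{for all }n\le m_0.
\end{equation}
\end{lem}
\begin{proof}
Take $\ell=H_0-L+K/2$ and $d_k=(U_k-NV_\ell)^+$. Since $d_0\le U_0\1_{[\ell,\infty)}$, \eqref{eq:h} shows that the sum in \eqref{eq:kernel} is at most $Ce^{H_0-\ell}\eta_0[h_L,H_0]=Ce^{L-K/2}$. Hence $d_{m_0}=o(N)$ and $U_{m_0}(\ell+1)<N$. This gives \eqref{eq:apriori}.

For \eqref{eq:mono} we may start from $N\delta_0$, by the rank coupling. Take $\ell=0$ and $d_k=(Q_0^kU_0-U_k)^+$. Then $U_n(0)\ge Nq_n(0)-NL^{-4}\ge NL^{-3}$ for $1\le n\le m_0$. Now use \eqref{eq:grow} $C\log L$ times.
\end{proof}

\section{Uniform estimates on the time scale $\log^3N$}

In this section we prove the two estimates from which Theorem \ref{thm:cum} and \eqref{eq:ld1} will follow. We put $\eps=\eps_L$ and work in a \emph{moving frame}: all positions at time $n$, including $H_n$, $Y_n$ and $\ell_n$, are increased by $\eps n$. Since $0\le\eps m_0\le1$, Lemma \ref{lem:barrier} remains true with $K$ in place of $2K/3$. Define
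$$\lambda(s)=-\pi^2\sigma^2s\Big(\frac{\Gamma'(1-s)}{\Gamma(1-s)}+c_*\Big),\qquad c_*=\log\frac{2\pi^2}{AA_1}+\frac{\int ue^u\nu_0(u)\,du}{\int e^u\nu_0(u)\,du}.$$

\begin{prop}\label{prop:levy}
Fix $s_0\in(1/2,1)$, and let $T=t_0L^3$ with $t_0=t_0(s_0)>0$ small enough. For every real $s<s_0$, uniformly in the initial configuration and in $j\le\log^2L$,
\begin{equation}\label{eq:levy1}
\log\E e^{s(H_{jT}-H_0)}=jt_0\lambda(s)+O(\log L).
\end{equation}
If the shape of $\eta_0$ has a stationary law and $\Delta=H_T-H_0$, then for each $k\ge1$
\begin{equation}\label{eq:levy2}
\E|\Delta|^k\le L^{o(1)},\qquad\E\big|\E[\Delta^k\mid\FF_0]-\mu_k\big|\le C_kL^{-c},\qquad\text{where }\sum_{k\ge0}\frac{\mu_ks^k}{k!}=e^{t_0\lambda(s)}.
\end{equation}
\end{prop}

\begin{prop}\label{prop:mrca}
Let $T_{\rm c}=L^3\log^{50}L$. With probability $1-o(1)$, uniformly in the initial configuration, all particles alive at time $T_{\rm c}$ descend from the same initial particle.
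\end{prop}

\subsection{Lower and upper estimates}
For $a\in\R$ and a large width $w$, put $a_k=a+(\eps-\eps_w)k$ and $\bar g_w(x)=g_w^+(x)+e^x$.

\begin{lem}\label{lem:upper}
Let $n_k$ be the number of particles of colour $1$ below $a_k-w+B$ at time $k$. For all $n$ and $R\ge0$,
$$\P\Big[\max_{k\le n}\eta^1_k[\bar g_w,a_k]\ge e^{-2B},\ \sum_{k\le n}n_k\le R\Big]\le C\big(\eta^1_0[\bar g_w,a]+Re^{-w}\big).$$
\end{lem}
\begin{proof}
We may assume that $\eta_0^1[\bar g_w,a]<e^{-2B}$. Stop at the first time $k\le n$ at which $\eta^1_k[\bar g_w,a_k]\ge e^{-2B}$ or $n_0+\dots+n_k>R$. Before this time all particles of colour $1$ lie below $a_k-2B$. So the conditional mean increment of $\eta^1_k[g_w^+,a_k]$ is at most $Ce^{-w}n_k$, and its stopped value has mean at most $\eta^1_0[g^+_w,a]+CRe^{-w}$. On the event in question, at the stopping time the particles of colour $1$ lie below $a_k-B$, and therefore
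$$e^{-2B}\le\eta^1_k[\bar g_w,a_k]\le C\big(\eta_k^1[g_w^+,a_k]+Re^{-w}\big).$$
Apply Markov's inequality.
\end{proof}

\begin{lem}\label{lem:lower}
Let $\Xi_k=\eta_k[f_w,a_k]$ and suppose that $\Xi_0\ge R$. Given $n$, call step $k$ \emph{harmless} if $\Xi_k\ge R$ or $\partial_k[f_w,a_k]\le1/n$. Then
$$\P\big[\text{for some $k\le n$, steps $1,\dots,k$ are harmless and }\Xi_k\le1\big]\le Cne^{-R}.$$
\end{lem}
\begin{proof}
Let $\Xi'_k=\Xi_k+\partial_k[f_w,a_k]$. By Lemma \ref{lem:test}, $\E[e^{-\Xi_k'}\mid\FF_{k-1}]\le e^{-\Xi_{k-1}}$. At a harmless step $e^{-\Xi_k}\le e^{1/n}e^{-\Xi_k'}+e^{-R}$. Hence
$$e^{-k/n-\Xi_k}\1\{\text{steps $1,\dots,k$ are harmless}\}+(n-k)e^{-R},\qquad k\le n,$$
is a nonnegative supermartingale, and the maximal inequality applies.
\end{proof}

\begin{lem}\label{lem:crude}
If $t_0$ is small enough, then for every initial configuration
\begin{align}
&\P\big[\max\nolimits_{k\le T}H_k>H_0+y\big]\le Ce^{-s_0y},&&y\ge0,\label{eq:up}\\
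&\P\big[\min\nolimits_{k\le L^3}H_k<H_0-C\log L\big]\le e^{-L^6},\label{eq:down}\\
&\P\big[\uM_n<H_n-L-\log^{10}L\big]\le L^{-4},&&n\ge L^3.\label{eq:width}
\end{align}
\end{lem}
\begin{proof}
We take $H_0=0$.

\step{Step 1. Proof of \eqref{eq:up}.} Give all particles colour $1$. Use Lemma \ref{lem:upper} with $a=y\ge1$, $w=L+y$ and $R=N(T+1)$. By \eqref{eq:h} and \eqref{eq:H}, its right-hand side is at most $Cye^{-y}$. On the negative half-line $h_L\le h_w\le C\bar g_w$. So outside the exceptional event $H_k\le a_k+C\le(1+Ct_0)y+C$ for all $k\le T$.

\step{Step 2. Proof of \eqref{eq:down}.} Use Lemma \ref{lem:lower} with $w=L-10\log L$, $R=cL^7$ and $a=-C_1\log L$. If a removed particle has positive weight, then every survivor has weight at least $ce^{-w}$. Thus all steps are harmless. For $y\ge L-w$ we have $h_w(x+y)\ge e^{cy}h_L(x)$, so $\Xi_0\ge R$ if $C_1$ is large. Finally $\Xi_k>1$ implies $Y_k\ge a_k-C\log L\ge-C\log L$, and \eqref{eq:H} applies.

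\step{Step 3. Proof of \eqref{eq:width}.} By the Markov property it suffices to prove the bound at time $n=C_2L^2\log L$, for a large constant $C_2$. Use Lemma \ref{lem:lower} with $w=2L$, $a=-\log L$ and $R=cL^c$. Suppose that $\ell_k\le-L-3\log L$ for all $k\le n$. Then $\partial_k[f_w,a_k]\le CL^{-4}$, so all steps are harmless. Hence w.o.p.\ $H_n\ge a_n-C\log L\ge(cC_2-C)\log L$. By \eqref{eq:up} this has probability at most $L^{-5}$.

So with probability at least $1-2L^{-5}$ we have $\uM_k\ge-L-3\log L$ for some $k\le n$. Applying \eqref{eq:mono} $O(\log^8L)$ times gives $\uM_n\ge-L-C\log^9L$. On the other hand $H_n\le C\log L$ with probability at least $1-L^{-5}$.
\end{proof}

Call a configuration \emph{good} if the system started from it satisfies
\begin{equation}\label{eq:good}
\ell_n\le H_n-L+4K\quad\text{and}\quad H_n\ge H_0-K^{3/2}\qquad\text{for all }1\le n\le L^3
\end{equation}
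with probability at least $1-\exp(-\log^4L)$.

\begin{lem}\label{lem:good}
For every initial configuration and every $n\ge L^3$, the configuration $\eta_n$ is good with probability at least $1-\exp(-\log^4L)$.
\end{lem}
\begin{proof}
By the Markov property and Markov's inequality, it suffices to show that \eqref{eq:good} holds w.o.p.\ for the process $(\eta_{L^3+n})_{n\ge0}$. Let $w=L-6K$ and $\iota=\eps_w-\eps$, so that $0\le\iota\le CKL^{-3}$. We have $h_w\le h_L\le C(h_w+Ke^{12K-L})$, and $NKe^{12K-L}=o(1)$. Therefore, with $R=ce^{cK}$,
\begin{equation}\label{eq:impl}
H(\eta)\ge a+K/2\ \Rightarrow\ \eta[f_w,a]\ge R,\qquad\eta[f_w,a]>1\ \Rightarrow\ H(\eta)\ge a-C.
\end{equation}
From each starting time $k\le2L^3$ apply \eqref{eq:apriori}, \eqref{eq:down}, and Lemma \ref{lem:lower} with $a=H_k-K/2$. With overwhelming probability none of the exceptional events occurs. From now on we argue deterministically.

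There is $n_0\in[m_0,L^3]$ such that $H_k\le H_{n_0}+K$ for all $k\in[n_0-m_0,n_0]$. Otherwise we could go backwards from time $L^3$ in steps of length at most $m_0$, gaining $K$ each time. We would find $k$ with $H_k\ge H_{L^3}+L$, contrary to \eqref{eq:down}.

We show by induction on $n\in(n_0,2L^3]$ that
$$\ell_n\le H_n-L+4K,\qquad H_n\ge H_k-K-\iota(n-k)\quad\text{for all }k\in[n_0,n].$$
The second claim at time $n-1$ and the choice of $n_0$ give $H_{n-m_0}\le H_{n-1}+2K+1$. With \eqref{eq:apriori} and \eqref{eq:H} this yields the first claim at time $n$. Then step $n$ is harmless for every level $a$. Indeed, if $\partial_n[f_w,a]>0$, then $\ell_n\ge a-w-1$, so $H_n\ge a+K$ and $\eta_n[f_w,a]\ge R$. Lemma \ref{lem:lower} and \eqref{eq:impl} now give the second claim at time $n$.
\end{proof}

\subsection{The effect of selection}
Fix a small $\gamma>0$. The symbol $O^*(z)$ denotes a quantity bounded by $L^{C\gamma}z$ for large $N$, where $C$ does not depend on $\gamma$. Let $p_n^i$ be the proportion of particles of colour $i$ at time $n$. For $\mathbf a=(a^1,a^2)$ put
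$$F_{\mathbf a}(\eta)=\exp\big(-\eta^1[\phi_L,a^1]-\eta^2[\phi_L,a^2]\big),\qquad z_n^i=p_n^ie^{H_n-a^i}.$$
By \eqref{eq:approx}, $F_{\mathbf a}(\eta_n)$ would be almost a martingale if no particles were removed. The next lemma computes the drift caused by their removal. It is the main step of the proof.

\begin{lem}\label{lem:drift}
Let $\eta_0$ be good and arbitrarily coloured, with $H_0=0$. Put $\tau=T\wedge\min\{k:|H_k|>\gamma^2\log L\}$. Uniformly in $n\le T$ and $|a^1|,|a^2|\le2\gamma\log L$,
\begin{gather}
\E F_{\mathbf a}(\eta_{n\wedge\tau})-F_{\mathbf a}(\eta_0)=\frac{\pi^2\sigma^2}{L^3}\,\E\sum_{k=1}^{n\wedge\tau}e^{-z_k^1-z_k^2}\sum_{i=1,2}z_k^i(H_k-a^i+c_*)+O^*(L^{-0.01}),\label{eq:drift1}\\
\frac1{L^3}\,\E\sum_{k=1}^\tau\big|F_{\mathbf a}(\eta_k)-e^{-z_k^1-z_k^2}\big|=O^*(L^{-0.01}).\label{eq:drift2}
\end{gather}
\end{lem}
\begin{proof}
For $k\le\tau$ we have $e^{Y_k}=O^*(1)$, and all the variables whose means we estimate are at most $L^C$. Hence we may neglect the event that $\mathcal A$ or \eqref{eq:good} fails. Outside it,
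\begin{equation}\label{eq:low}
\ell_k\le-L+\gamma\log L,\qquad1\le k\le\tau.
\end{equation}

\step{Step 1. Occupation estimates.} Let $t\in\{1,\chi\}$. Branching multiplies the mean of $\eta_k[e^{tx}]$ by $e^{\Psi(t)+t\eps}$. By \eqref{eq:low}, selection removes $O^*(L^{-3})$ at each step. At time $\tau$ the value is $O^*(1)$. Optional stopping therefore gives
\begin{equation}\label{eq:occ}
\E\sum_{k\le\tau}e^{Y_k}=O^*(L^2),\qquad\E\sum_{k\le\tau}\eta_k[e^{\chi x}]=O^*(1).
\end{equation}

\step{Step 2. Fourier modes.} Put $\omega=\pi/L$ and $e_j(x)=\omega^{-1}e^x\sin(j\omega x)$, so that $|e_j(x)|\le je^x\min(|x|,|x+L|)$. Let $1\le j\le L^{0.21}$ and $\delta_j=(j^2-1)\sigma^2\omega^2/2$. Expanding $\Psi(1+ij\omega)$ gives
$$Pe_j(x+\eps)=(1-\delta_j)e_j(x)+O(j^3L^{-2}e^x).$$
Thus for each colour $\eta_k^i[e_j]=(1-\delta_j)\eta^i_{k-1}[e_j]+I_k+J_k$. Here $I_k$ collects the last error term and the removed particles, and $J_k$ is the martingale difference produced by branching. The conditional variance of $J_k$ is $O^*(j^2\eta_{k-1}[e^{\chi x}])$. By \eqref{eq:low} and \eqref{eq:occ},
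$$|\eta_0^i[e_j]|\le Cj,\qquad\E\sum_{k\le\tau}|I_k|=O^*(j^3),\qquad\E\sum_{k\le\tau}J_k^2=O^*(j^2).$$
Solve the recursion, and use orthogonality of the $J_k$ and the Cauchy--Schwarz inequality. For $j\ge2$ we get
$$\E\sum_{k\le\tau}|\eta_k^i[e_j]|=O^*\big(j^3/\delta_j+(L^3j^2/\delta_j)^{1/2}\big)=O^*(L^{2.5}).$$
Since $\delta_1=0$, in the same way $\E\sum_{l\le k\le\tau}|\eta^i_k[e_1]-\eta^i_{k-l}[e_1]|=O^*(L^{2.5})$ for each $l\le L^2$.

Let $m_1=L^{1.6}$ and $m_2=L^{1.9}$. Call a time $n\in[3m_2,\tau]$ \emph{regular} if, for both colours and for each $k\in\{n,\ n-m_2,\ n-2m_2,\ n-m_2-m_1,\ n-2m_2-m_1\}$,
$$e^{Y_k}\le L^{-0.99},\qquad\big|\eta_k^i[e_1]-\eta_n^i[e_1]\big|+\sum_{2\le j\le L^{0.21}}j\,|\eta_k^i[e_j]|\le L^{-0.07}.$$
By Markov's inequality, the mean number of times $n\le\tau$ that are not regular is $O^*(L^{2.99})$.

Fix a regular time $n$, and put $Z^i=\eta_n^i[g_L^+]$ and $Z=Z^1+Z^2$. For $x\le\gamma\log L$ and $|a|\le2\gamma\log L$, each of $e^a\phi_L(x-a)$, $e^ah_L(x-a)$ and $-Ae_1(x)$ equals $g_L^+(x)+O^*(e^x+e^{-L})$. Hence, with errors $O^*(L^{-0.99})$,
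\begin{equation}\label{eq:Z}
\eta_n^i[\phi_L,a]\approx Z^ie^{-a},\qquad Z\approx e^{H_n},\qquad-A\eta_n^i[e_1]\approx Z^i.
\end{equation}

\step{Step 3. The profile at an intermediate distance.} We claim that for $k\in\{n-m_2,n-2m_2\}$
\begin{equation}\label{eq:profile}
U_k^i(-L+u)=Nue^{-u}\Big(\frac{2\pi^2}AZ^i+O^*(L^{-0.07})\Big),\qquad L^{0.81}\le u\le2L^{0.96}.
\end{equation}
During $3m_2$ steps the frame moves by $O(L^{-0.1})$, which does not affect \eqref{eq:profile}. So in Steps 3 and 4 we freeze the frame and use \eqref{eq:rec}.

Put $x=-L+u$ and $k'=k-m_1$. Note that $e^x(P^*)^lf(x)=\E[e^{x-S_l}f(x-S_l)]$. For $k'\le j<k$ the function $e^y|U^i_{j+1}-P^*U^i_j|(y)$ is $O^*(1)$ everywhere. By \eqref{eq:low} and the definition of $\mathcal A$, it is at most $N^{-1/3}$ when $|y-x|\le u/2$. Also $\P[|S_l|>u/2]\le2\exp(-cL^{0.02})$ for $l\le m_1$. Hence $e^xU^i_k(x)=e^x(P^*)^{m_1}U^i_{k'}(x)+O(L^{-9})$. By \eqref{eq:llt},
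\begin{align*}
e^x(P^*)^{m_1}U^i_{k'}(x)&=\int e^y\int_0^\infty e^{-t}p_{m_1}(x-y+t)\,dt\,\eta^i_{k'}(dy)\\
&=\int e^y\mathfrak g_{m_1}(x-y)\,\eta^i_{k'}(dy)+O(L^{-2.59}).
\end{align*}
We replace $\mathfrak g_{m_1}(x-y)$ by the Dirichlet heat kernel of $[-L,0]$, extended to all $y$ by the method of images. This costs $O(L^{-9})$: the other images are at distance at least $u/2$ if $y\ge-L-u/2$, and the remaining particles have total weight at most $Ne^{-L-u/2}$. The integral becomes
$$\frac{2\omega}L\sum_{j\ge1}e^{-j^2\omega^2\sigma^2m_1/2}\sin(j\omega x)\,\eta_{k'}^i[e_j].$$
The terms with $j>L^{0.21}$ are negligible. Since $|\sin(j\omega x)|\le j\omega u$, the other terms with $j\ge2$ sum to $O(uL^{-3.07})$. By \eqref{eq:Z}, the first term equals $uL^{-3}(2\pi^2Z^i/A+O^*(L^{-0.07}))$. This proves \eqref{eq:profile}.

\step{Step 4. The profile at the edge.} Put $\ell=-L+\log(2\pi^2Z/(AA_1))$ and $\pi^i=Z^i/Z$. For $k$ as in Step 3 let $d=|U_k^i-\pi^iNV_\ell|$. By \eqref{eq:V} and \eqref{eq:profile}, $d\{j\}=O^*(Nje^{-j}L^{-0.07})$ for $2L^{0.81}\le j\le L^{0.96}$. For smaller $j$ we use $\sum_je^jU_k\{j\}\le C(N+e^{Y_k-\ell})=O^*(NL^{2.01})$. Together these give
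\begin{equation}\label{eq:init}
m_2^{-3/2}\sum_{j\le L^{0.96}}(1+j)e^jd\{j\}=O^*\big(NL^{-2.85}(L^{2.81}+L^{2.82})\big)=O^*(NL^{-0.03}).
\end{equation}
Apply Lemma \ref{lem:edge}, from time $n-2m_2$, to the positive and the negative part of $U_k-NV_\ell$. We obtain $\sup|U_k-NV_\ell|=O^*(NL^{-0.03})$ for all $k\in[n-m_2,n]$. The function $P^*V_\ell$ crosses the level $1$ at $\ell$ with a strictly negative derivative. So by \eqref{eq:rec} there is $\delta=O^*(L^{-0.03})$ such that $|\ell_k-\ell|\le\delta$ for all $k\in(n-m_2,n]$.

In this time interval, by the first identity in \eqref{eq:rec}, the functions $(U_k^i-\pi^iNV_{\ell-\delta})^+$ satisfy \eqref{eq:sub} with $\ell-\delta$ in place of $\ell$. Likewise $(\pi^iNV_{\ell+\delta}-U_k^i)^+$ satisfy it with $\ell+\delta$. At time $n-m_2$ they are at most $d+C\delta NV_{\ell\mp\delta}$, and the second summand is invariant under $Q_{\ell\mp\delta}$. Lemma \ref{lem:edge} and \eqref{eq:init} give
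$$\sup|U_k^i-\pi^iNV_\ell|=O^*(NL^{-0.03}),\qquad k=n-1,\ n.$$
In particular $p_n^i=\pi^i+O^*(L^{-0.03})$.

The tail function of $\partial_n^i$ is $P^*U^i_{n-1}+\EE^i_{n-1}-U_n^i$. It is therefore within $O^*(NL^{-0.03})$ of the tail function of the density $\pi^iN\nu_0(\cdot-\ell)$. The total variation of $\phi_L(\cdot-a)$ on $(-\infty,\ell+1]$ is $O^*(e^{-L})$. On $[\ell-B,\ell]$ we have $\phi_L(x-a)=Ae^{x-a}(x-a+L)+O^*(e^{-L}/L)$. Integrating by parts and using \eqref{eq:V}, we conclude that
\begin{equation}\label{eq:loss}
\partial^i_n[\phi_L,a]=\frac{\pi^2\sigma^2}{L^3}\,Z^ie^{-a}(\log Z-a+c_*)+O^*(L^{-3.03}).
\end{equation}

\step{Step 5. Conclusion.} At regular times $\eta_n^i[\phi_L,a^i]=z_n^i+O^*(L^{-0.03})$, and $F_{\mathbf a}$ is bounded. This proves \eqref{eq:drift2}. Let $\eta_k'=\eta_k+\partial_k$. By \eqref{eq:approx}, on $\{k\le\tau\}$
$$\E[F_{\mathbf a}(\eta_k')\mid\FF_{k-1}]-F_{\mathbf a}(\eta_{k-1})=O^*(L^{-2}\eta_{k-1}[e^{\chi x}]).$$
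By \eqref{eq:occ} these terms contribute $O^*(L^{-2})$ in total. By \eqref{eq:low} we have $\partial^i_k[\phi_L,a^i]=O^*(L^{-3})$ for all $k\le\tau$, so
$$F_{\mathbf a}(\eta_k)-F_{\mathbf a}(\eta_k')=F_{\mathbf a}(\eta_k)\sum_i\partial_k^i[\phi_L,a^i]+O^*(L^{-6}).$$
Insert \eqref{eq:Z} and \eqref{eq:loss} at regular times. The other times contribute $O^*(L^{-0.01})$ to each side of \eqref{eq:drift1}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:levy}}
Let $s$ range over a compact subset of the half-plane $\{\Re s<s_0\}$. Write $F_a=F_{(a,a)}$ and define
$$W_s(\eta)=1+s\int_\R e^{sa}\big(\1_{a>0}-F_a(\eta)\big)\,da.$$
For $x\le C$ and $a\ge0$, the definition of $\phi_L$ gives $|\phi_L(x-a)|\le Ce^{-s_0a}(h_L(x)+e^{-L})$. Together with \eqref{eq:h} this shows that, for every configuration and every $a\ge0$,
\begin{equation}\label{eq:Ftail}
|1-F_{H+a}|\le Ce^{-s_0a},\qquad F_{H-a}\le(1+CL^{-3})\exp(-ce^{ca}),\qquad\sup_{a'\in\R}F_{a'}\le1+CL^{-3}.
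\end{equation}
Hence $e^{-sH}W_s$ is a bounded function of the shape. For real $s$ it is also bounded below by a positive constant. This follows from \eqref{eq:Ftail}, because $W_s=s\int e^{sa}(1-F_a)\,da$ for $s>0$ and $W_s=|s|\int e^{sa}F_a\,da$ for $s<0$.

\step{Step 1. One block.} Let $\eta_0$ be good with $H_0=0$. Take $a^1=a^2=a$ in Lemma \ref{lem:drift}, multiply by $-se^{sa}$, and integrate over $|a|\le\gamma\log L$. By \eqref{eq:Ftail}, up to time $\tau$ the rest of the line contributes $O(L^{-c\gamma+C\gamma^2})$. With $z=e^{H-a}$ we have
$$1+s\int e^{sa}(\1_{a>0}-e^{-z})\,da=\Gamma(1-s)e^{sH},$$
$$-s\pi^2\sigma^2\int e^{sa}ze^{-z}(\log z+c_*)\,da=\lambda(s)\Gamma(1-s)e^{sH}.$$
Fix $\gamma$ so small that all errors are negative powers of $L$. The stopping can be removed, since \eqref{eq:up}, \eqref{eq:down}, \eqref{eq:good} and $|H_k|\le CL^3$ imply
$$\E\big[1+\max\nolimits_{k\le T}|e^{sH_k}|;\ \tau<T\big]\le L^{-c}.$$
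We obtain $\E W_s(\eta_n)=W_s(\eta_0)+L^{-3}\lambda(s)\sum_{k=1}^n\E W_s(\eta_k)+O(L^{-c})$ for all $n\le T$. By Gronwall's lemma,
\begin{equation}\label{eq:block}
\E W_s(\eta_T)=e^{t_0\lambda(s)}W_s(\eta_0)+O(L^{-c}).
\end{equation}
From \eqref{eq:drift2} we also obtain
\begin{equation}\label{eq:avg}
\frac1T\,\E\sum_{k=1}^T\big|e^{-sH_k}W_s(\eta_k)-\Gamma(1-s)\big|=O(L^{-c}).
\end{equation}

\step{Step 2. Proof of \eqref{eq:levy1}.} Let $\eta_0$ be arbitrary with $H_0=0$, let $s$ be real, and put $u_j=\E W_s(\eta_{jT})\asymp\E e^{sH_{jT}}$. By \eqref{eq:up} and \eqref{eq:down}, $\log\E e^{sH_{jT}}=O(j\log L)$ for each $s<s_0$. This covers bounded $j$. For $jT\ge L^3$, we apply \eqref{eq:block} when $\eta_{jT}$ is good, and Lemma \ref{lem:good} with H\"older's inequality otherwise:
$$|u_{j+1}-e^{t_0\lambda(s)}u_j|\le CL^{-c}u_j+L^{Cj}\exp(-c\log^4L).$$
For $j\le\log^2L$ the right-hand side is $O(L^{-c}u_j)$, and \eqref{eq:levy1} follows.

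\step{Step 3. Proof of \eqref{eq:levy2}.} By stationarity, $\eta_0$ is good with probability at least $1-\exp(-\log^4L)$. So \eqref{eq:up}, \eqref{eq:down} and \eqref{eq:good} give $\E e^{|\Delta|/2}\le L^{o(1)}$, which proves the first claim. By stationarity again, \eqref{eq:avg} shows that the bounded variable $e^{-sH_k}W_s(\eta_k)-\Gamma(1-s)$ is $O(L^{-c})$ in $L^2(\P)$ for every $k$. We use this for $k=0$ and $k=T$ in \eqref{eq:block}. By the Cauchy--Schwarz inequality,
$$\E\big|\E[e^{s\Delta}\mid\FF_0]-e^{t_0\lambda(s)}\big|=O(L^{-c})\qquad\text{uniformly for }|s|=1/4.$$
Cauchy's integral formula gives the second claim.\qed

\subsection{Proof of Proposition \ref{prop:mrca}}
Colour the initial particles by independent fair coins. Given that two of them have descendants at time $T_{\rm c}$, both colours are present at that time with probability at least $1/2$. So it suffices to show that, for an arbitrary colouring, one colour dies out by time $T_{\rm c}$ with probability $1-o(1)$. Put $J=\log^{12}L$. By Lemma \ref{lem:good}, we may neglect the event that some $\eta_n$ with $L^3\le n\le T_{\rm c}$ is not good.

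\step{Step 1. One colour becomes rare.} Define
$$\Pi^1(\eta)=\int_\R\big(F_{(a,a)}(\eta)-F_{(a-\log2,\,a)}(\eta)\big)\,da,$$
and define $\Pi^2$ symmetrically. Both are bounded, by \eqref{eq:Ftail} applied to $\eta$ and to $\eta$ with one colour shifted. Integrate Lemma \ref{lem:drift} over $a$ and remove the stopping as above. For good $\eta_0$ and $n\le T$ this gives
\begin{equation}\label{eq:Pi}
\begin{gathered}
\E\Pi^i(\eta_n)=\Pi^i(\eta_0)-\frac{\pi^2\sigma^2}{L^3}\,\E\sum_{k=1}^n\varrho(p_k^i)+O(L^{-c}),\\
\frac1T\,\E\sum_{k=1}^T\big|\Pi^i(\eta_k)-\log(1+p^i_k)\big|=O(L^{-c}),
\end{gathered}
\end{equation}
where $\varrho(p)=\frac{2p}{1+p}\log2-\log(1+p)$. The function $(1+p)\varrho(p)$ vanishes at $0$ and $1$, and its second derivative is at most $-1/2$. Hence $\varrho(p)\ge p(1-p)/8$.

Sum \eqref{eq:Pi} over $J^4$ consecutive blocks, starting at time $L^3$. We find that the time average of $\E[p^1_kp^2_k]$ is $O(J^{-4})$, and then so is that of $\E\min_i|\Pi^i(\eta_k)|$. Let $n_*$ be the first time $n\ge L^3$ with $\min_i\Pi^i(\eta_n)\le J^{-3}$. Then $n_*\le L^3+J^4T$ with probability $1-O(1/J)$. Rename the colours at this stopping time so that $\Pi^1(\eta_{n_*})\le J^{-3}$. Applying \eqref{eq:Pi} to the next $J$ blocks gives $\E\sum_{k\le JT}p^1_{n_*+k}\le CTJ^{-2}$. Thus, with probability $1-o(1)$,
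$$\sum_{k\le JT}Np^1_{n_*+k}\le R:=NL^3/J.$$

\step{Step 2. The rare colour falls behind.} Use Lemma \ref{lem:upper} from time $n_*$ with this $R$, with $a=Y_{n_*}+3\log L$ and with $w=L-\frac12\log J$. Its right-hand side is $O(L^{-2}+J^{-1/2})$. So with probability $1-o(1)$,
$$Y^1_{n_*+JT}\le H_{n_*}+C\log L-cJ\log J.$$
On the other hand, iterating \eqref{eq:levy1} with $s=-1$ and using Markov's inequality, we get $H_{n_*+JT}\ge H_{n_*}-CJ$ with probability $1-o(1)$. Hence the lag $H_k-Y_k^1$ is at least $J$ at time $k=n_*+JT$.

\step{Step 3. The lag grows geometrically.} By \eqref{eq:down} and \eqref{eq:width}, with probability $1-o(1)$
\begin{equation}\label{eq:fence}
H_n\ge H_k-C\log L,\qquad\uM_n\ge H_k-L-2\log^{10}L
\end{equation}
whenever $L^3\le k\le n\le T_{\rm c}$ and $n-k\le L^3$. Suppose that at time $k$ colour $1$ is present and has lag $y\ge J$. Use Lemma \ref{lem:upper} for the next $L^3$ steps with
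$$a=Y^1_k+3\log L,\qquad w=L-\min(y,L/2)+3\log^{10}L,\qquad R=0.$$
The levels $a_j$ decrease, so on \eqref{eq:fence} all the numbers $n_j$ vanish. Thus, up to an event of probability $O(L^{-2})$, we have $Y^1_{k+L^3}\le a-c(L-w)$, and the new lag is at least $y+c\min(y,L/2)$. After $C\log L$ repetitions the lag exceeds $2L$. By \eqref{eq:fence}, no particle of colour $1$ is then left. The total time used is less than $T_{\rm c}$.\qed

\section{Proofs of Theorems \ref{thm:cum} and \ref{thm:ld}}

\subsection{Cumulants and central limit theorem}
For $z\in\R^N$ let $\osc z=\max z_i-\min z_i$. Then $\osc(x'-x)$ is a metric on shapes. The following lemma turns the existence of a common ancestor into loss of memory.

\begin{lem}\label{lem:mix}
For large $N$, any two systems $x(n)$, $x'(n)$ in the rank coupling satisfy
$$\E\osc(x'(n)-x(n))\le2^{-\lfloor n/T_{\rm c}\rfloor}\osc(x'(0)-x(0)).$$
\end{lem}
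\begin{proof}
The oscillation never increases, so it suffices to consider $n=T_{\rm c}$. Put $z=x'(0)-x(0)$. For $t\in[0,1]$ let $x^t(n)$ be the system started from $x(0)+tz$ and driven by the same array. It is Lipschitz in $t$. For fixed $t$, almost surely there are no ties among the children in the first $n$ steps. The genealogy is then constant near $t$, and $\frac d{dt}x^t_i(n)=z_{j(i)}$, where $j(i)$ is the rank of the initial ancestor of particle $i$. If all particles have the same ancestor, this vector has oscillation zero. In any case its oscillation is at most $\osc z$. Integrate over $t$, and use Fubini's theorem and Proposition \ref{prop:mrca}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cum}]
After $CL$ steps the shapes stay in a compact set. By Lemma \ref{lem:mix} they have a unique stationary law. Take $s_0=3/4$ and let $\Delta_i=H_{(i+1)T}-H_{iT}$, in the moving frame. Then $|\Delta_i|\le CL^3$. The values of $\Delta_i$ for two coupled systems differ by at most twice the oscillation of their difference at time $iT$.

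\step{Step 1. Distant blocks.} We bound the joint cumulant of $\Delta_{i_1},\dots,\Delta_{i_k}$ for $i_1\le\dots\le i_k$. Let $g=i_{r+1}-i_r$ be the largest gap, and suppose that $g\ge1$. At time $(i_r+1)T$ start a second system from $N\delta_0$, driven by the same array. Replace $\Delta_{i_{r+1}},\dots,\Delta_{i_k}$ by its increments. They are independent of $\Delta_{i_1},\dots,\Delta_{i_r}$, so the new joint cumulant vanishes. By multilinearity and Lemma \ref{lem:mix},
\begin{equation}\label{eq:far}
|\kappa(\Delta_{i_1},\dots,\Delta_{i_k})|\le L^{C_k}2^{-gT/T_{\rm c}}\le L^{C_k}\exp\Big(-\frac{c_k(i_k-i_1)}{\log^{50}L}\Big).
\end{equation}
Up to a deterministic constant, $M_n$ is the sum of the $\Delta_i$ with $i<j=\lfloor n/T\rfloor$ and of $M_n-H_{jT}$. The last variable has the same boundedness and Lipschitz properties as $\Delta_j$, so it may replace $\Delta_j$ in \eqref{eq:far}. Moreover, by Lemma \ref{lem:mix}, the joint cumulants of the $\Delta_i$ differ from their stationary values by an amount exponentially small in $i_1$. Hence, for fixed $N$ and $k\ge2$, we have $\kappa_k(M_n)=n\kappa_{k,N}+O(1)$, where in the stationary regime
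\begin{equation}\label{eq:sum}
T\kappa_{k,N}=\sum_{i_2,\dots,i_k\in\mathbb Z}\kappa(\Delta_0,\Delta_{i_2},\dots,\Delta_{i_k}).
\end{equation}

\step{Step 2. Nearby blocks.} By \eqref{eq:far}, the terms of \eqref{eq:sum} with $\max|i_j|>\log^{52}L$ sum to $O(1/L)$. For the other terms we use \eqref{eq:levy2}. Interpolation between $L^1(\P)$ and $L^4(\P)$ shows that $\E[\Delta_i^r\mid\FF_{iT}]-\mu_r$ is $O(L^{-c})$ in $L^2(\P)$. Conditioning successively from the last block backwards, we get
$$\E\big[\Delta_{j_1}^{r_1}\cdots\Delta_{j_l}^{r_l}\big]=\mu_{r_1}\cdots\mu_{r_l}+O(L^{-c})$$
uniformly in $j_1<\dots<j_l$. Joint cumulants are polynomials in these moments. So each term of \eqref{eq:sum} is $O(L^{-c})$, except the diagonal one, which is $t_0\lambda^{(k)}(0)+O(L^{-c})$. Therefore
$$L^3\kappa_{k,N}=\lambda^{(k)}(0)+O(L^{-c}\log^{52k}L).$$
The series for $\Gamma'/\Gamma$ gives
\begin{equation}\label{eq:series}
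\lambda(s)-s\lambda'(0)=\pi^2\sigma^2\sum_{j\ge1}\frac{s^2}{j(j-s)}.
\end{equation}
Thus $\lambda^{(k)}(0)=\pi^2\sigma^2k!\,\zeta(k)$, which proves \eqref{eq:cum}.

\step{Step 3. The central limit theorem.} By Lemma \ref{lem:mix}, the series $\sum_n(\E[M_{n+1}-M_n\mid\eta_0]-v_N)$ defines a bounded function of the initial shape. So in the stationary regime $M_n-M_0-nv_N$ is the sum of a bounded term and a martingale with bounded, stationary and ergodic increments. The functional central limit theorem for martingales applies, and the variance is $\kappa_{2,N}$. Changing the initial configuration changes $M_n$ by a bounded amount.
\end{proof}

\subsection{Large deviations}

\begin{proof}[Proof of \eqref{eq:ld1}]
Estimate \eqref{eq:levy1} is uniform in the initial configuration, so we can iterate it with $j=\log^2L$. Since $|H_n-M_n|\le CL$, we get
$$\Lambda_N(s)=-s\eps_L+L^{-3}(\lambda(s)+o(1)),\qquad s<1.$$
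By Jensen's inequality $\Lambda_N(s)\ge sv_N$. Taking small $s$ of both signs gives $v_N=-\eps_L+L^{-3}(\lambda'(0)+o(1))$. Now use \eqref{eq:series}.
\end{proof}

For the other two regimes we return to the fixed frame and use a spine. Under $\widehat\P_s$, one initial particle is marked. At each step one child of the marked particle inherits the mark, and the law of its displacement is tilted by $e^{sx}$. All other displacements are unchanged. Let $S_n$ be the displacement of the spine after $n$ steps; under $\widehat\P_1$ it is the walk of Section 2.2. Let $\mathcal S_n$ be the event that the spine has not been removed by time $n$. By the many-to-one formula, the contribution to $\E\eta_n[e^{sx}]$ of the descendants of a particle at $x_i$ equals $e^{sx_i}$ times
$$G_n=e^{n\Psi(s)}\widehat\P_s[\mathcal S_n]=\widehat\E_1\big[e^{(s-1)S_n};\,\mathcal S_n\big].$$
Let $G_n^+$ be the supremum of $G_n$ over all marked configurations. Let $G_n^-$ be its value when the system starts from a single particle. Since $e^{sM_n}\le\eta_n[e^{sx}]\le Ne^{sM_n}$ for $s>0$, the Markov property and \eqref{eq:sandwich} give
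\begin{equation}\label{eq:spine}
\log G_n^--C(1+s)L\le n\Lambda_N(s)\le\log G_n^+.
\end{equation}

\begin{lem}\label{lem:kill}
Fix $t\in(0,1)$ and $\delta>0$. Put $\rho=\Psi'(t)<0$, $I=\Psi(t)-t\rho$ and $n_1=(1+\delta)I^{-1}\log N$. Conditionally on the steps of the spine, the following holds w.o.p. For all $j\ge0$ and $j+n_1\le n\le L^2\log L$, the event $\mathcal S_n$ implies
$$S_n-S_j\ge\rho n_1-C\sqrt L.$$
\end{lem}
\begin{proof}
Place the spine at the origin at time $j$. From time $j+1$ on, the unmarked particles dominate an $(N-1)$-branching random walk started from one particle at $-B$ and independent of the steps of the spine. After $\sqrt L$ steps this system has $b^{\sqrt L}$ particles above $-C\sqrt L$. By Cram\'er's theorem we can fix $l$ such that
$$\mu:=\tfrac12b^l\,\P[X_1+\dots+X_l>\rho l]\ge e^{lI/(1+\delta/2)}.$$
A group of $k\le(N-1)b^{-l}$ particles, evolving alone, is not affected by selection during $l$ steps. So if $k$ particles lie above $x$, then $l$ steps later at least $\mu k$ particles lie above $x+\rho l$. This follows from monotonicity and Chebyshev's inequality, outside an event of probability $C/k$.

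Iterate this and then use \eqref{eq:grow}. We find that w.o.p.\ all $N-1$ particles lie above $\rho n_1-C\sqrt L$ at time $j+n_1-1$. By \eqref{eq:mono} this persists up to time $L^2\log L$, with a larger $C$. One step later these particles have at least $N$ children, so the spine cannot survive below all of them.
\end{proof}

\begin{proof}[Proof of \eqref{eq:ld2}]
Write $l=\log N$ and $s=1+\theta/l$. Put $\bar S_k=\max_{j\le k}S_j$ and $D_k=\bar S_k-S_k$, and for $w>0$ let
$$E_n(w)=\widehat\E_1\big[e^{\theta S_n/l};\ \max\nolimits_{k\le n}D_k\le wl\big],\qquad z_w=w^{-2}\Theta(\theta w).$$

\step{Step 1. A random walk estimate.} We claim that for $\delta>0$, large $N$ and all $n$,
\begin{equation}\label{eq:draw}
c\exp\Big(\frac{\sigma^2n}{2l^2}(z_w-\delta)\Big)\le E_n(w)\le C\exp\Big(\frac{\sigma^2n}{2l^2}(z_w+\delta)\Big).
\end{equation}
For $(w',\theta')$ close to $(w,\theta)$, put $z=w'^{-2}\Theta(\theta'w')$ and $u(x)=\sinh(\sqrt z(w'-x))/\sqrt z$. Then $u>0$ on $[0,w')$, $u''=zu$ and $u'(0)=-\theta'u(0)$. Consider
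$$\Phi_k=e^{\theta\bar S_k/l}\,u(D_k/l)\,\1\{D_1,\dots,D_k\le wl\}.$$

For the upper bound take $w'>w$ and $\theta'>\theta$. Then $e^{\theta x}u(0)\le u(-x)$ for small $x\ge0$. On $\{D_1,\dots,D_k\le wl\}$ this gives $\Phi_{k+1}\le e^{\theta\bar S_k/l}u((D_k-\xi_{k+1})/l)$, where $\xi_{k+1}=S_{k+1}-S_k$. As $u\ge c$ near $[0,w]$, Taylor's formula bounds the conditional mean of $\Phi_{k+1}$ by $(1+\sigma^2z/(2l^2)+O(l^{-3}))\Phi_k$.

For the lower bound take $w'=w$ and $\theta'<\theta$, and use $\tilde u=u+\delta'u^2$ in place of $u$, with $\delta'$ small. Then $e^{\theta x}\tilde u(0)\ge\tilde u(-x)$ for small $x\ge0$, and $\tilde u\le0$ just to the right of $w$. So the inequality for $\Phi_{k+1}$ is reversed. On $[0,w]$ we have $\tilde u''\ge(z-C\delta')\tilde u+c\delta'$, and the last term absorbs the Taylor remainder. This proves \eqref{eq:draw}.

\step{Step 2. Lower estimate.} Start from one particle and take $n=l^4$. Given the spine, the mean number of particles above it at time $k$, even without selection, is at most $C\sum_{j<k}e^{S_j-S_k}$. If $\max_{k\le n}D_k\le(1-\delta)l$, then the conditional probability that the spine is removed is at most $Cn^2N^{-\delta}$. Hence $G_n^-\ge\frac12E_n(1-\delta)$. By \eqref{eq:spine} and \eqref{eq:draw}, $\liminf l^2\Lambda_N(s)\ge\sigma^2(z_{1-\delta}-\delta)/2$.

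\step{Step 3. Upper estimate.} Take $n=al^2$ with $a$ fixed. In Lemma \ref{lem:kill} we have $I\ge t|\rho|$. So for $t$ close to $1$, w.o.p.\ $\mathcal S_n$ implies $S_j-S_k\le(1+2\delta)l$ whenever $j+n_1\le k\le n$. For $0\le k-j<n_1$ the same bound holds w.o.p.\ by Hoeffding's inequality. Since $\widehat\E_1e^{2\theta S_n/l}$ is bounded, $G_n^+\le E_n(1+2\delta)+o(1)$. Use \eqref{eq:spine} and \eqref{eq:draw}. Then let $N\to\infty$, $a\to\infty$ and $\delta\to0$, in this order.
\end{proof}

\begin{proof}[Proof of \eqref{eq:ld3}]
\step{Step 1. Upper estimate for $\Lambda_N$.} Use Lemma \ref{lem:kill} with $t=\bar s$. By the definition of $\bar s$ we have $\Psi(s)-s\rho=(s/\bar s)I$. So under $\widehat\P_s$ the rate function of $S_n/n$ takes the value $(s/\bar s-1)I$ at $\rho$. By Cram\'er's theorem, uniformly in the marked configuration,
$$1-\widehat\P_s[\mathcal S_{n_1}]\ge\tfrac12\,\widehat\P_s\big[S_{n_1}<\rho n_1-C\sqrt L\big]=N^{(1+\delta)(1-s/\bar s)+o(1)}.$$
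Since $n_1=O(\log N)$ and $\delta$ is arbitrary, \eqref{eq:spine} gives $\Psi(s)-\Lambda_N(s)\ge N^{1-s/\bar s+o(1)}$.

\step{Step 2. Lower estimate for $\Lambda_N$.} Fix $t\in(\bar s,1)$. Consider the branching random walk without selection, started from one particle at the origin. Let $\Sigma_k$ be the sum of $e^{tx}$ over its $k$th generation. For $r>1$ the many-to-one formula gives
$$e^{-k\Psi(rt)}\,\E\Sigma_k^r=\widehat\E_{rt}\big[(e^{-tS_k}\Sigma_k)^{r-1}\big].$$
Write $e^{-tS_k}\Sigma_k=1+\sum_{i<k}\Omega_i$, where $\Omega_i$ comes from the descendants of the siblings of the spine in generation $k-i$. By independence,
$$\widehat\E_{rt}\Omega_i^{r-1}\le Ce^{i(\Psi(t)-\Psi(rt))}\,\E\Sigma_i^{r-1}.$$
Let $v(x)=\Psi(x)/x$, and let $\bar v(r)$ be the maximum of $v$ on $[t,t\max(r,1)]$. We claim that $\E\Sigma_k^r\le\exp(krt\bar v(r)+o(k))$ for all $r>0$. For $r\le1$ this is Jensen's inequality. If it holds for $r-1$, then
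$$\widehat\E_{rt}\Omega_i^{r-1}\le C\exp\big(irt(\bar v(r-1)-v(rt))+o(i)\big),$$
and summing over $i$ gives the claim for $r$.

Now take $r=s/t$. Since $v<v(s)$ on $(\bar s,s)$, the last bound decays geometrically in $i$. Hence $\widehat\E_s(e^{-tS_k}\Sigma_k)^{r-1}\le C$ for all $k$. If the spine is removed at step $k$, then $N$ particles lie to its right, so $e^{-tS_k}\Sigma_k\ge N$. This has probability at most $CN^{1-r}$. Thus $\widehat\P_s[\mathcal S_n]\ge1/2$ for $n=cN^{r-1}$. By \eqref{eq:spine}, $\Psi(s)-\Lambda_N(s)\le CLN^{1-s/t}$. Let $t\downarrow\bar s$.
\end{proof}

\subsection{First passage times}

\begin{proof}[Proof of Corollary \ref{cor:fp}]
The first statement follows from the functional central limit theorem for $M_n$, obtained in the proof of Theorem \ref{thm:cum}, by the usual inversion.

For the second, consider the convex function $\Lambda_N(s)+\rho^*s$. It vanishes at $0$ and is negative at $1$. By \eqref{eq:ld3} it converges to $\Psi(s)+\rho^*s$ for $s>1$. So it has a unique positive root $\alpha_N$, and $\alpha_N\to\alpha_0$. Its slopes near $\alpha_0$ are bounded above and below by positive constants. Therefore
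$$\alpha_N-\alpha_0\asymp\Psi(\alpha_0)-\Lambda_N(\alpha_0)=N^{1-\alpha_0/\alpha_1+o(1)}.$$

Now fix $N$ and $k$. By \eqref{eq:sandwich}, up to a constant the sequence $(M_{jk}+\rho^*jk)_{j\ge0}$ lies between two random walks with i.i.d.\ steps, distributed as $M_k'+\rho^*k-CL$ and $M'_k+\rho^*k$. Also $|M_{n+1}-M_n|\le B$. By the Cram\'er--Lundberg theorem, the supremum of each of these walks has an exponential tail, whose exponent is the positive root of the logarithmic moment generating function of its step. By \eqref{eq:sandwich}, both roots tend to $\alpha_N$ as $k\to\infty$. Hence $u^{-1}\log\P[\tau_u<\infty]\to-\alpha_N$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} {\sc E. A\"id\'ekon.} Convergence in law of the minimum of a branching random walk. {\em Ann. Probab.}, 41, 1362--1426, 2013.

\bibitem{AHS} {\sc E. A\"id\'ekon, Y. Hu, Z. Shi.} Large deviations for level sets of a branching Brownian motion and Gaussian free fields. {\em J. Math. Sci.}, 238, 348--365, 2019.

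\bibitem{BG} {\sc J. B\'erard, J.-B. Gou\'er\'e.} Brunet--Derrida behavior of branching-selection particle systems on the line. {\em Comm. Math. Phys.}, 298, 323--342, 2010.

\bibitem{BBS} {\sc J. Berestycki, N. Berestycki, J. Schweinsberg.} The genealogy of branching Brownian motion with absorption. {\em Ann. Probab.}, 41, 527--618, 2013.

\bibitem{biggins} {\sc J. D. Biggins.} The first- and last-birth problems for a multitype age-dependent branching process. {\em Adv. in Appl. Probab.}, 8, 446--459, 1976.

\bibitem{BD1} {\sc \'E. Brunet, B. Derrida.} Shift in the velocity of a front due to a cutoff. {\em Phys. Rev. E}, 56, 2597--2604, 1997.

\bibitem{BD2} {\sc \'E. Brunet, B. Derrida.} Effect of microscopic noise on front propagation. {\em J. Stat. Phys.}, 103, 269--282, 2001.

\bibitem{BDMM} {\sc \'E. Brunet, B. Derrida, A. H. Mueller, S. Munier.} Phenomenological theory giving the full statistics of the position of fluctuating pulled fronts. {\em Phys. Rev. E}, 73, 056126, 2006.

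\bibitem{BIM} {\sc D. Buraczewski, A. Iksanov, B. Mallein.} On the derivative martingale in a branching random walk. {\em Ann. Probab.}, 49, 1164--1204, 2021.

\bibitem{BM} {\sc D. Buraczewski, M. Ma\'slanka.} Large deviation estimates for branching random walks. {\em ESAIM Probab. Stat.}, 23, 823--840, 2019.

\bibitem{DS} {\sc B. Derrida, Z. Shi.} Large deviations for the branching Brownian motion in presence of selection or coalescence. {\em J. Stat. Phys.}, 163, 1285--1311, 2016.

\bibitem{DL} {\sc R. Durrett, T. M. Liggett.} Fixed points of the smoothing transformation. {\em Z. Wahrsch. Verw. Gebiete}, 64, 275--301, 1983.

\bibitem{DR} {\sc R. Durrett, D. Remenik.} Brunet--Derrida particle systems, free boundary problems and Wiener--Hopf equations. {\em Ann. Probab.}, 39, 2043--2078, 2011.

\bibitem{hammersley} {\sc J. M. Hammersley.} Postulates for subadditive processes. {\em Ann. Probab.}, 2, 652--680, 1974.

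\bibitem{JO} {\sc P. Jelenkovi\'c, M. Olvera-Cravioto.} Maximums on trees. {\em Stochastic Process. Appl.}, 125, 217--232, 2015.

\bibitem{kingman} {\sc J. F. C. Kingman.} The first birth problem for an age-dependent branching process. {\em Ann. Probab.}, 3, 790--801, 1975.

\bibitem{Ly} {\sc R. Lyons.} A simple path to Biggins' martingale convergence for branching random walk. In {\em Classical and Modern Branching Processes}, 217--221, Springer, 1997.

\bibitem{M} {\sc P. Maillard.} Speed and fluctuations of $N$-particle branching Brownian motion with spatial selection. {\em Probab. Theory Related Fields}, 166, 1061--1173, 2016.

\bibitem{MMQ} {\sc C. Mueller, L. Mytnik, J. Quastel.} Effect of noise on front propagation in reaction-diffusion equations of KPP type. {\em Invent. Math.}, 184, 405--453, 2011.

\bibitem{N} {\sc J. Neveu.} Multiplicative martingales for spatial branching processes. In {\em Seminar on Stochastic Processes, 1987}, 223--242, Birkh\"auser, 1988.

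\bibitem{NRR} {\sc J. Nolen, J.-M. Roquejoffre, L. Ryzhik.} Convergence to a single wave in the Fisher--KPP equation. {\em Chinese Ann. Math. Ser. B}, 38, 629--646, 2017.

\bibitem{Petrov} {\sc V. V. Petrov.} {\em Sums of Independent Random Variables}. Springer, 1975.

\bibitem{Shi} {\sc Z. Shi.} {\em Branching Random Walks}. Lecture Notes in Math. 2151, Springer, 2015.

\end{thebibliography}
\end{document}
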